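\documentclass[10pt]{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\begin{document}

\title{Uniformly rotating vortex patches joining a Kirchhoff ellipse\\ to a pair of point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Kirchhoff ellipse of aspect ratio $4.61\ldots$, at which the mode $m=4$ bifurcates, is joined to the corotating pair of point vortices by a continuum of uniformly rotating vortex patches. Along it, a single patch with analytic boundary pinches into a figure eight and splits in two. This establishes the connection found numerically by Cerretelli and Williamson. The proof rests on a compact convex set of Herglotz functions which is invariant under a natural iteration for the rotating patch equation. \\

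\textit{Keywords: global bifurcation, V-states, Kirchhoff ellipses, vortex pairs, Herglotz functions, Schwarz function, Euler}
\end{abstract}

\section{Introduction}

In this article we prove that two classical rotating flows, the elliptical vortex and the pair of equal point vortices, belong to one connected family of rotating vortex patches. We work with the 2D Euler equations for the vorticity,
\begin{align*}
\omega_t+v\cdot\nabla\omega=0,\qquad v=\nabla^{\perp}\Delta^{-1}\omega,\qquad (z,t)\in\C\times\R .
\end{align*}
By Yudovich's theorem \cite{Yu}, the characteristic function of a bounded set $D$ generates a unique global weak solution. If this solution is $1_{e^{i\Omega t}D}$, then $D$ is called a V-state with angular velocity $\Omega$.

The ellipse of semiaxes $1$ and $r$ is a V-state with $\Omega=r/(1+r)^2$, as Kirchhoff \cite{Ki} discovered. Deem and Zabusky \cite{DZ} found $m$-fold V-states numerically, and these were constructed near the disk by Burbea \cite{Bu} and by Hmidi, Mateu and Verdera \cite{HMV}. Kamm \cite{Ka} computed further branches which leave the family of ellipses. Their local existence was proved by Hmidi and Mateu \cite{HM1} and, with analytic boundaries, by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG}. There is one such branch for each $m\geq3$, and it starts where
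\begin{align}\label{puntos}
\frac m2\,(1-Q^2)=1+Q^m,\qquad Q=\frac{1-r}{1+r}.
\end{align}
See \cite{DHR} for a finer local study of the case $m=4$.

A second source of V-states is the desingularization of point vortices. Saffman and Szeto \cite{SS} computed pairs of equal corotating patches, from small disks up to contact. Small pairs were constructed by Turkington \cite{Tu} and by Hmidi and Mateu \cite{HM2}.

Numerically, these two families are the same. Cerretelli and Williamson \cite{CW}, motivated by vortex merger, continued the pairs past the moment of contact. They found simply connected dumbbells, which reach the ellipses at the point $m=4$ of \eqref{puntos}; see also \cite{LW}. To our knowledge this connection has not been proved, and the branches that leave the ellipses have only been described near their starting points.

Few results on V-states go beyond perturbation theory. Hassainia, Masmoudi and Wheeler \cite{HMW} continued the branches from the disk until the relative angular velocity of the fluid degenerates on the boundary. The closest work to ours is that of Garc\'ia and Haziot \cite{GH}, who continued the pairs until either a similar degeneration occurs or the distance between the patches tends to zero. Huang, Tong and Zheng \cite{HTZ} constructed $m$-fold V-states with corners for $m\geq12$ by a fixed point argument, and Castro-L\'opez and G\'omez-Serrano \cite{CG} obtained a non-convex analytic V-state with computer assistance. Connections between classical equilibria are known in other settings: see Crowdy and Marshall \cite{CM} for explicit flows which contain point vortices as well as patches, and Qin and Zhan \cite{QZ} for vortex rings.

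Our first theorem establishes the connection between the ellipse and the point vortex pair. There are two obstacles. First, the family must pass through a singular patch, where formulations by conformal maps break down. Second, infinitely many branches with the same symmetries leave the ellipses, so symmetry and the angular monotonicity used in \cite{HMW} cannot decide where a given branch goes.

Our second theorem removes both obstacles. The velocity inside a patch is described by a holomorphic function. We ask that this function extend to a half-plane with positive real part, and we show that a natural iteration preserves this property. The property gives compactness regardless of the topology of the patch, and it singles out the mode $m=4$.

\subsection{The contour equations}

We write $z=x+iy=\rho e^{i\theta}$, $\pa=\frac12(\pa_x-i\pa_y)$, $B_R=\{|z|<R\}$ and $\HH=\{x>0\}$. For a bounded measurable set $D$ let
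\begin{align*}
\Psi_D(z)=-\frac2\pi\int_D\log|z-\zeta|\,dA(\zeta),\qquad g_D(z)=-\pa\Psi_D(z)=\frac1\pi\int_D\frac{dA(\zeta)}{z-\zeta}.
\end{align*}
Then $\Delta\Psi_D=-4\cdot1_D$ and $\Psi_D\in C^{1,\alpha}_{loc}$ for all $\alpha<1$, uniformly for $D\subset B_1$. If $D_n\subset B_1$ and $1_{D_n}\to1_D$ in $L^1$, then $\Psi_{D_n}\to\Psi_D$ in $C^1_{loc}$ and $g_{D_n}\to g_D$ uniformly. The function $g_D$ is holomorphic outside $\overline D$, while
\begin{align*}
f_D(z)=\bar z-g_D(z)
\end{align*}
is holomorphic in the interior of $D$.

In a frame rotating with angular velocity $\Omega$, the velocity induced by $1_D$ is $-\frac14\nabla^\perp U$, where
\begin{align}\label{defU}
U=\Psi_D+2\Omega|z|^2-c .
\end{align}
An open set $D$ is a V-state if, for some constant $c$,
\begin{align}\label{contorno}
U=0\quad\text{on }\pa D.
\end{align}
This requires no regularity of $\pa D$. Indeed, $1_DU$ is then Lipschitz with gradient $1_D\nabla U$, so that $\operatorname{div}(1_D\nabla^\perp U)=0$. Inside $D$ we have
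\begin{align}\label{dU}
\pa U=f_D-\beta\bar z,\qquad \beta=1-2\Omega .
\end{align}
Thus a V-state can be recovered as a level set from the holomorphic function $f_D/\beta$, which will be our unknown.

\subsection{Functional spaces}

We use the set
\begin{align*}
\PP=\left\{p:\HH\to\HH\ \text{holomorphic},\quad p(\bar z)=\overline{p(z)},\quad p(1)=1\right\},
\end{align*}
with the topology of locally uniform convergence. It is convex, compact and metrizable. By the Herglotz representation theorem, the formula
\begin{align}\label{herglotz}
p(z)=\int_{[0,\infty]}\frac{(1+t)z}{z^2+t}\,d\nu(t)
\end{align}
is a homeomorphism between the probability measures $\nu$ on $[0,\infty]$ and $\PP$. Here and below, integrands are extended to $t=\infty$ by continuity. For $x>0$, $p(x)/x$ is nonincreasing and $xp(x)$ is nondecreasing.

Given $0<\ka<1$ and $p\in\PP$, we define on $\HH$
\begin{align}\label{defu}
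F(z)=\frac12+\ka\int_1^zp(\zeta)\,d\zeta,\qquad u(z)=2\Re F(z)-|z|^2,\qquad D_+=\{z\in\HH: u(z)>0\}.
\end{align}
The patch $D=D(\ka,p)$ is the interior of the closure of $D_+\cup(-D_+)$. We will see that $D\subset B_1$. The choice $p=z$ gives ellipses and the choice $p=1/z$ gives annuli. For $p=1$ and $\ka\to1$ we get two disks which shrink to $\pm1$.

To compare patches with point vortices, we associate to $D$ the probability measure $\mu_D=|D|^{-1}1_D\,dA$. We denote by $\mathcal M$ the space of probability measures on $\overline{B_1}$ with the weak topology.

\subsection{Theorems and outline of the proofs}

The solution of \eqref{puntos} for $m=4$, and the corresponding angular velocity, are
\begin{align*}
Q_*=\sqrt{\sqrt2-1},\qquad r_*=\frac{1-Q_*}{1+Q_*}=0.2168\ldots,\qquad \Omega_*=\frac{2-\sqrt2}4 .
\end{align*}
Let $E_*=\{x^2+y^2/r_*^2<1\}$. Section \ref{secconexion} contains the proof of the main result.

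\begin{theorem}\label{teoconexion}
There is a compact connected set $\mathcal C\subset\R\times\mathcal M$ which contains the ellipse $(\Omega_*,\mu_{E_*})$ and the point vortex pair $\left(0,\frac12(\delta_1+\delta_{-1})\right)$, and has the following properties.

Every other element of $\mathcal C$ is of the form $(\Omega,\mu_D)$, where $D\subset B_1$ is a V-state with angular velocity $\Omega\in(0,\frac14]$. The set $D$ is symmetric with respect to both axes, $\pm1\in\pa D$, and $D$ is not an ellipse. It is of one of three types:
\begin{itemize}
\item[(I)] A single patch, bounded by an analytic Jordan curve.
\item[(II)] A figure eight: two Jordan domains whose closures meet only at the origin, and whose boundaries are analytic away from the origin.
\item[(III)] A pair: two Jordan domains with analytic boundaries and disjoint closures.
\end{itemize}
The elements near the ellipse are of type (I), and those near the point vortex pair are of type (III). There is an element of type (II) which is a limit of elements of type (I).
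\end{theorem}

\begin{rem}
In particular, every $\Omega\in(0,\Omega_*)$ is attained on $\mathcal C$, and there are simply connected analytic V-states of diameter $2$ with area bounded below and an arbitrarily thin neck. The angular velocity tends to $0$ at the point vortex end because the vorticity stays equal to $1$ while the area tends to $0$.
\end{rem}

\begin{rem}
As usual with degree arguments, we obtain a continuum. We do not prove that it is an arc, or that the figure eight is unique. We do not treat the other half of the branch $m=4$, which numerically ends in a patch with two corners \cite{CW,LW}.
\end{rem}

The invariance property behind Theorem \ref{teoconexion} is proved in Section \ref{secinvariancia}.

\begin{theorem}\label{teoinvariancia}
Let $0<\ka<1$, $p\in\PP$ and $D=D(\ka,p)$. Then $f_D$ extends from $D_+$ to a holomorphic function on $\HH$ with nonnegative real part.
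\end{theorem}

From now on $f_D$ denotes this extension. Theorem \ref{teoinvariancia} lets us look for V-states as fixed points of the map $p\mapsto f_D/f_D(1)$ on $\PP$. We find all the ways in which fixed points can degenerate, and conclude with an index argument of the kind introduced by Rabinowitz \cite{Ra}. To prove Theorem \ref{teoinvariancia}, we continue the Schwarz function of $\pa D_+$ by running the fluid trajectories in imaginary time.

The use of an invariant set of Herglotz functions is inspired by Epstein's construction of the Feigenbaum function \cite{Ep}. Iterations of level sets of the stream function appear in \cite{HTZ}. The contraction argument of Section \ref{secinvariancia} is that of Earle and Hamilton \cite{EH}, and the use of Hamiltonian trajectories there resembles the computation of Brown measures in \cite{HH}.

\section{Existence of the connecting family}\label{secconexion}

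Throughout this section we assume Theorem \ref{teoinvariancia}. We set
\begin{align*}
T_\ka(p)=\frac{f_{D(\ka,p)}}{f_{D(\ka,p)}(1)},\qquad
\NN=\left\{(\ka,p)\in(0,1)\times\PP:\ T_\ka(p)=p,\ \ p\neq z,\ \ p\neq 1/z\right\}.
\end{align*}
The two ends of the family will be the following points of $[0,1]\times\PP$:
\begin{align*}
\mathbf e=(\ka_*,z),\quad \ka_*=\frac{2Q_*}{1+Q_*^2},\qquad\text{and}\qquad \mathbf v=(1,1).
\end{align*}
We prove Theorem \ref{teoconexion} by checking six statements:
\begin{enumerate}
\item The map $(\ka,p)\mapsto T_\ka(p)$ is well defined and continuous from $(0,1)\times\PP$ to $\PP$.
\item Every element of $\NN$ gives a V-state of type (I), (II) or (III), with $0<\Omega\leq\frac14$.
\item The only possible point of $\overline\NN\setminus\NN$ with $\ka<1$ is $\mathbf e$.
\item The only possible point of $\overline\NN$ with $\ka=1$ is $\mathbf v$.
\item For $\ka$ close to $1$, the fixed points near $p=1$ have total index $1$.
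\item The points $\mathbf e$ and $\mathbf v$ lie in the same component of $\NN\cup\{\mathbf e,\mathbf v\}$.
\end{enumerate}

We call a bounded set $G$ \emph{lobed} if, up to a null set,
\begin{align*}
G=\{\pm\rho e^{i\theta}:\ |\theta|<\gamma(\rho)\}
\end{align*}
for a measurable function $\gamma$ with values in $[0,\frac\pi2]$. The facts we need about lobed sets are collected in Lemma \ref{lemalobulos}. When a sequence $(\ka_n,p_n)$ is given, the objects attached to it carry the index $n$, and we pass to subsequences without comment.

\subsection{Step 1}

\begin{lemma}\label{lemanivel}
Let $0<\ka<1$ and $p\in\PP$.
\begin{itemize}
\item[(a)] There are $a\in[0,1)$ and $\gamma:(a,1)\to(0,\frac\pi2]$ such that $D_+=\{\rho e^{i\theta}: a<\rho<1,\ |\theta|<\gamma(\rho)\}$. In particular, $D_+$ is connected and $D$ is lobed.
\item[(b)] The gradient of $u$ does not vanish on $\Gamma=\{z\in\HH:u=0\}$. Hence $\Gamma=\pa D_+\cap\HH$, and $\Gamma$ is locally an analytic arc.
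\item[(c)] If $p\neq1/z$, then $\gamma$ is continuous and tends to $0$ as $\rho\to1$, and also as $\rho\to a$ if $a>0$. In particular $D$ is not radial.
\item[(d)] If $(\ka_n,p_n)\to(\ka,p)$, then $1_{D_n}\to1_D$ in $L^1$, and each compact subset of $D_+$ lies in $D_n$ for large $n$.
\end{itemize}
\end{lemma}

\begin{proof}
Integrating \eqref{herglotz} and using $\log s\leq s-1$, we find
\begin{align}\label{cotau}
u(z)=1-|z|^2+\ka\int(1+t)\log\left|\frac{z^2+t}{1+t}\right|d\nu(t)\leq(1-\ka)(1-|z|^2).
\end{align}
Moreover
\begin{align}\label{utheta}
\pa_\theta u=-2\ka\Im(zp(z))=-2\ka\Im(z^2)\Lambda(z),\qquad \Lambda(z)=\int\frac{t(1+t)}{|z^2+t|^2}\,d\nu(t).
\end{align}
So $u$ is even in $\theta$ and nonincreasing for $0\leq\theta<\frac\pi2$. If $p\neq1/z$, then $\pa_\theta u<0$ in the open first quadrant. If $p=1/z$, then $u$ is radial.

On the real axis, the derivative of $u$ with respect to $x^2$ is $\ka p(x)/x-1$. Hence $u$ is a concave function of $x^2$, which vanishes at $x=1$ with negative derivative. It is therefore positive exactly on an interval $(a,1)$, and its zeros are simple. These facts give (a), (b) and (c). Part (d) follows because $u_n\to u$ locally uniformly and $\Gamma$ has measure zero.
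\end{proof}

By symmetry, $f_D$ is real on the real axis. Suppose that $f_D(1)=0$. Then $f_D\equiv0$ by Theorem \ref{teoinvariancia} and the minimum principle, so $\pa_\theta\Psi_D=0$ in $D_+$. By \eqref{psitheta}, $D$ is radial, and so $p=1/z$. But then $D$ is an annulus with $a>0$ and $f_D=a^2/z$, which is a contradiction. Hence $f_D(1)>0$ and $T_\ka(p)\in\PP$.

If $(\ka_n,p_n)\to(\ka,p)$ in $(0,1)\times\PP$, then $f_{D_n}\to f_D$ on a small disk in $D_+$, by Lemma \ref{lemanivel}(d). Holomorphic functions with nonnegative real part form a normal family, so the convergence is locally uniform in $\HH$. Thus $T$ is continuous.

\subsection{Step 2}

Let $T_\ka(p)=p$ and $D=D(\ka,p)$. We write $f=f_D$ and $g=g_D$, and we define
\begin{align*}
\beta=\frac{f(1)}{\ka}=\frac{1-g(1)}{\ka},\qquad \Omega=\frac{1-\beta}2 .
\end{align*}
We fix the constant in \eqref{defU} by $U(1)=0$. Since $f=\beta\ka p$, formula \eqref{dU} gives
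\begin{align}\label{Uu}
U=\beta u\quad\text{in }D_+\cup\Gamma .
\end{align}
In particular $U=0$ on $\Gamma$. It remains to understand how $D$ meets the imaginary axis. In the rest of this step we assume $p\neq1/z$.

\begin{lemma}\label{lemaagujeros}
We have $0<\Omega\leq\frac14$, that is, $\frac12\leq\beta<1$. If $\gamma(R)=\frac\pi2$ for some $R\in(a,1)$, then $B_R\subset D$.
\end{lemma}

\begin{proof}
The vector field $(x,-y)$ is divergence free and tangent to $\pa\HH$. If $V\subset\HH$ is a bounded open set with $\pa V\cap\HH\subset\Gamma$, then $1_VU$ is Lipschitz in $\HH$, and therefore
\begin{align}\label{virial}
\Re\int_V\bar z\,\pa U\,dA=\frac12\int_V(xU_x-yU_y)\,dA=0 .
\end{align}
By symmetry the same holds on $V\cup(-V)$. Take $V=D_+$ and use $\pa U=2\Omega\bar z-g$. In the notation of Lemma \ref{lemalobulos}, we get $2\Omega M(D)=N(D)$. Since $D$ is lobed and not radial, \eqref{NM} gives $0<\Omega\leq\frac14$.

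Now let $\gamma(R)=\frac\pi2$, and put $G=B_R\setminus\overline D$ and $D'=D\setminus B_R$. The half circle $\pa B_R\cap\HH$ lies in $D_+$, so we may take $V=G\cap\HH$ in \eqref{virial}. In $B_R$ we have $g=\bar z-g_G+g_{D'}$, and hence $\pa U=-\beta\bar z+g_G-g_{D'}$. Both $M$ and $N$ change sign under a rotation by $\frac\pi2$. We obtain
\begin{align*}
0=\big[\beta M(iG)-N(iG)\big]+\frac1\pi\int_G|z|^2\left(\Re\int_{D'}\frac{dA(\zeta)}{\zeta^2-z^2}\right)dA(z).
\end{align*}
The set $iG$ is lobed and $\beta\geq\frac12$, so the square bracket is nonnegative by \eqref{NM}. The set $D'$ is lobed and not radial, so the term in parentheses is positive by \eqref{arco}. Hence $|G|=0$, which means that $B_R\subset D$.
\end{proof}

\begin{lemma}\label{lematipos}
The set $D$ satisfies \eqref{contorno}. It is of type (I), (II) or (III) according to whether $U(0)$ is positive, zero or negative.
\end{lemma}

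\begin{proof}
By \eqref{psitheta}, $U$ is strictly decreasing in $\theta\in[0,\frac\pi2]$ on every circle centered at the origin.

Suppose first that $\gamma<\frac\pi2$ on $(a,1)$. By Lemma \ref{lemanivel}, $D_+$ is a Jordan domain, bounded by the arcs $\theta=\pm\gamma(\rho)$ and their endpoints $a$ and $1$. Then \eqref{Uu} and continuity give \eqref{contorno}. If $a=0$, then $D$ is of type (II) and $U(0)=0$. If $a>0$, then $D$ is of type (III). In that case $\Delta U=8\Omega>0$ in $B_a$ and $U\leq U(a)=0$ on $\pa B_a$, so $U(0)<0$.

Otherwise, let $b<1$ be the largest radius with $\gamma(b)=\frac\pi2$. By Lemma \ref{lemaagujeros}, $B_b\subset D$. So $\pa D$ is the Jordan curve formed by the arc $\theta=\gamma(\rho)$, $b\leq\rho\leq1$, and its reflections, and \eqref{contorno} holds. This curve is analytic except possibly at $\pm ib$.

The function $\bar z-g$ is holomorphic in $B_b$ and purely imaginary on $(-ib,ib)$. Hence the measure in \eqref{herglotz} has no mass in $[0,b^2)$, and $\Im f(iy)\geq0$ for $0<y<b$. By \eqref{dU},
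\begin{align*}
U_y(iy)=-2\Im f(iy)-2\beta y\leq-2\beta y,\qquad 0<y<b .
\end{align*}
It follows that $U(0)>0$ and $\nabla U(ib)\neq0$. Thus $\nabla U\neq0$ on all of $\pa D$, and $\pa D$ is $C^{1,\alpha}$.

We finish with two known results. The Newtonian potential of a bounded $C^{1,\alpha}$ domain is $C^{2,\alpha}$ up to the boundary from each side \cite{MOV}. Next, suppose that a $C^1$ function vanishes on a $C^1$ curve with nonzero gradient, is $C^2$ up to the curve from each side, and has constant Laplacian on each side. Then the curve is analytic, by Kinderlehrer, Nirenberg and Spruck \cite{KNS} (this is also how analyticity is obtained in \cite{HMW}). Hence $D$ is of type (I).
\end{proof}

\subsection{Step 3}

Let $(\ka_n,p_n)\in\NN$ converge to $(\ka,p)\notin\NN$, with $\ka<1$. Since $T$ is continuous, either $\ka=0$ or $p\in\{z,1/z\}$.

Suppose that $\ka>0$ and $p=1/z$. The limit patch is an annulus $\{a<|z|<1\}$ with $a>0$, and $U>0$ on it by \eqref{Uu}. Fix $R\in(a,1)$. For large $n$ we have $u_n(R)>0$, and $U_n>0$ on $\pa B_R$. Hence $\Gamma_n$ does not meet $\pa B_R$, and $\gamma_n(R)=\frac\pi2$. Lemma \ref{lemaagujeros} gives $B_R\subset D_n$, which contradicts Lemma \ref{lemanivel}(d).

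In the remaining cases $\ka_np_n\to\ka z$, and the following lemma completes the step.

\begin{lemma}\label{lemaelipse}
If $(\ka_n,p_n)\in\NN$ and $\ka_np_n\to\ka z$ with $0\leq\ka<1$, then $\ka=\ka_*$.
\end{lemma}

\begin{proof}
We compare $D_n$ with the ellipse $E_n=D(\ka_n,z)$. It has semiaxes $1$ and $r_n=\sqrt{(1-\ka_n)/(1+\ka_n)}$. In the coordinates $z=\sigma(\cos\eta+ir_n\sin\eta)$, it is the positivity set of
\begin{align*}
u_n^0=1-|z|^2+\ka_n(\Re z^2-1)=(1-\ka_n)(1-\sigma^2).
\end{align*}
Let $E$, $r$ and $u^0$ be the limits of these objects, and let $Q=\frac{1-r}{1+r}$. Then
\begin{align*}
\ka=\frac{2Q}{1+Q^2},\qquad \frac r{1-\ka}=\frac{1+Q^2}{1-Q^2}.
\end{align*}
We may assume $\beta_n\to\beta\in[\frac12,1]$. Since $u_n\to u^0$ locally uniformly in $\HH$, we have $1_{D_n}\to1_E$ in $L^1$. Hence $U_n$ converges uniformly on $\overline{B_1}$ to $U=\Psi_E+(1-\beta)|z|^2-c$, and $U=\beta u^0$ in $E$. By Lemma \ref{lemaintegrales}, $\beta\ka=Q$. In particular
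\begin{align}\label{betaQ}
\beta=\tfrac12(1+Q^2)\qquad\text{if }\ka>0 .
\end{align}
We have $U>0$ in $E$, and $U<0$ in $\overline{B_1}\setminus\overline E$ by \eqref{psitheta}. So, for large $n$, $D_n$ is of type (I) and $\pa D_n$ lies in an arbitrarily small neighborhood of $\pa E$.

\medskip
\underline{The linearized equation.} The function $U_n/\beta_n-u_n^0$ is harmonic in $D_n$, even in $x$ and in $y$, and zero at $z=1$. It is not identically zero, because $p_n\neq z$. We write it as $\ep_nh_n$, with $\ep_n>0$ and $\max_{\overline{D_n}}|h_n|=1$. Then
\begin{align}\label{borde}
(1-\ka_n)(\sigma^2-1)=\ep_nh_n\quad\text{on }\pa D_n .
\end{align}
By the maximum principle $\ep_n\to0$. Also, $D_n$ and $E_n$ differ only within a band $|\sigma-1|\leq C\ep_n$. Therefore the measures $m_n=\ep_n^{-1}(1_{D_n}-1_{E_n})\,dA$ have total variation at most $Cs$ on every disk of radius $s$. It follows that their potentials $\phi_n=\ep_n^{-1}(\Psi_{D_n}-\Psi_{E_n})$ are bounded and equicontinuous on $\overline{B_1}$.

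In $E_n$, the function $\Psi_{E_n}+|z|^2$ is a linear combination of $1$ and $\Re z^2$. The gradients $\nabla\Psi_{E_n}$ are equicontinuous, so the same formula holds on $\overline{D_n}$ with an error $o(\ep_n)$. Consequently
\begin{align}\label{hn}
\beta_nh_n=\phi_n+c_n'+c_n''\Re z^2+o(1)\quad\text{uniformly on }\overline{D_n}.
\end{align}
The constants $c_n'$ and $c_n''$ are bounded, since $D_n$ contains a fixed disk. So there is a continuous function $h$ on $\overline{B_1}$ with $\max_{\overline{D_n}}|h_n-h|\to0$. It is harmonic in $E$, with $h(1)=0$ and $\max_{\overline E}|h|=1$.

Let $z(\eta)=\cos\eta+ir\sin\eta$. By \eqref{borde}, $m_n$ converges weakly to the measure $\frac{r}{2(1-\ka)}h(z(\eta))\,d\eta$ on $\pa E$. The limit of \eqref{hn} on $\pa E$ is then
\begin{align*}
\beta h(z(\eta))=-\frac{r}{\pi(1-\ka)}\int_0^{2\pi}\log|z(\eta)-z(\eta')|\,h(z(\eta'))\,d\eta'+c'+c''\cos2\eta .
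\end{align*}
Write $h(z(\eta))=\sum_{j\text{ even}}\hat h_j\cos j\eta$. Lemma \ref{lemaintegrales} gives
\begin{align}\label{modos}
\left(\beta-\frac{1+Q^2}{1-Q^2}\,\frac{1+Q^j}{j}\right)\hat h_j=0,\qquad j=4,6,8,\dots
\end{align}
Hence only finitely many $\hat h_j$ are nonzero. Each $\cos j\eta$ is the restriction to $\pa E$ of a harmonic polynomial of degree $j$, so $h$ is a harmonic polynomial in $E$.

\medskip
\underline{Selection of the mode.} In $D_n\cap\HH$ we have $\ep_n\pa h_n=\ka_n(p_n-z)$. By \eqref{herglotz},
\begin{align*}
\frac{\pa h_n}{1-z^2}=\frac{\ka_n}{\ep_n}\int_{[0,\infty)}\frac{z}{z^2+t}\,d\nu_n(t).
\end{align*}
The right-hand side is holomorphic in $\HH$ with nonnegative real part. By normality, the same is true of the odd rational function $\pa h/(1-z^2)$. This function has no pole at $1$, hence none at $-1$, and so it is an odd polynomial. A polynomial with nonnegative real part in $\HH$ has degree at most one. Therefore $\pa h=\lambda z(1-z^2)$ with $\lambda\geq0$, that is,
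\begin{align*}
h=-\frac\lambda2\Re(1-z^2)^2 .
\end{align*}
Since $h\not\equiv0$, its degree is exactly $4$, and $\hat h_4\neq0$. If $\ka=0$, then $Q=0$ and \eqref{modos} gives $\beta=\frac14$, which is impossible. So $\ka>0$, and \eqref{betaQ} and \eqref{modos} give $2(1-Q^2)=1+Q^4$. This means that $Q=Q_*$.
\end{proof}

\subsection{Step 4}

We first derive a functional equation. Let $(\ka,p)\in\NN$ and put $S=f+g$. This function is continuous in $\HH$, holomorphic in $\HH\setminus\overline D$, and equal to $\bar w$ at the points $w\in\Gamma$. In other words, it is the Schwarz function of $\Gamma$. The equation $u=0$ on $\Gamma$ reads
\begin{align}\label{funcional}
F(S(w))+F(w)=wS(w).
\end{align}
Near $w=1$ and outside $\overline D$, both sides are holomorphic and continuous up to the analytic arc $\Gamma$. So they agree there. For real $w>1$ we have $g(w)>0$, because $D\subset B_1$, and thus $S(w)>0$. By analytic continuation, \eqref{funcional} holds for all $w>1$. Differentiating it and using $\beta F'=f$, we get
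\begin{align}\label{edo}
S'(w)\big(\beta w-f(S(w))\big)=f(w)-\beta S(w),\qquad w>1 .
\end{align}

\begin{lemma}\label{lemasublineal}
If $(\ka,p)\in\NN$, then $f(w)/w\to0$ as $w\to+\infty$.
\end{lemma}

\begin{proof}
By \eqref{herglotz}, $f(w)=Qw+k(w)$ with a constant $Q\geq0$ and $k(w)=o(w)$. Since $p\neq z$, the function $wk(w)$ is positive and nondecreasing. So $K(w)=\beta F(w)-\frac12Qw^2$, which is a primitive of $k$, tends to $+\infty$ and is $o(w^2)$.

Suppose that $Q>0$, and write $S=Qw+Y$, where $Y=k+g$ is positive and $o(w)$. The terms of order $w^2$ in \eqref{funcional} give $\beta=\frac12(1+Q^2)$. What remains of the equation is
\begin{align*}
\tfrac12(1-Q^2)\,wY=\tfrac12QY^2+K(S)+K(w).
\end{align*}
Now $wg(w)$ is bounded and $K(S(w))\to+\infty$. Hence $wK'(w)\geq2K(w)>0$ for large $w$. Thus $K(w)/w^2$ is eventually positive and nondecreasing, which contradicts $K=o(w^2)$.
\end{proof}

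\begin{lemma}\label{lemapuntos}
If $(\ka_n,p_n)\in\NN$ converges to $(1,p)$, then $p=1$ and $\Omega_n\to0$.
\end{lemma}

\begin{proof}
By \eqref{cotau}, the limit of $u_n$ is nonpositive. It is real analytic and not identically zero, so it is negative almost everywhere. Hence $|D_n|\to0$ and $g_n\to0$ uniformly. This gives $\beta_n\to1$, $\Omega_n\to0$ and $f_n\to p$. The limit of \eqref{edo} is
\begin{align}\label{involucion}
p'(w)\big(w-p(p(w))\big)=0 .
\end{align}
So $p$ is either constant or an involution of $\HH$. In the second case it is an automorphism which fixes $1$ and has real derivative there, so it is $z$ or $1/z$. We exclude these two possibilities.

\medskip
\underline{The case $p=z$.} By Lemma \ref{lemasublineal}, for large $n$ there is $L_n>1$ with $f_n(L_n)=L_n/2$. Since $f_n\to z$, we have $L_n\to\infty$. The functions $f_n(L_nw)/L_n$ belong to $\frac12\PP$, so we may assume that they converge to some $\tilde f$ with $\tilde f(1)=\frac12$. For $x\geq1$ we have $f_n(x)/x\leq f_n(1)<1$, and hence $\tilde f(w)\leq w$ for all $w>0$.

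Equation \eqref{edo} is invariant under this rescaling, and $g_n(L_nw)/L_n\to0$. Therefore $\tilde f$ solves \eqref{involucion}. It is not constant, because $\tilde f(\frac14)\leq\frac14$. It is not an involution, because $\tilde f(\tilde f(1))\leq\frac12$. This is a contradiction.

\medskip
\underline{The case $p=1/z$.} We drop the index $n$. All implicit constants are independent of it. With $\Lambda$ as in \eqref{utheta}, let
\begin{align*}
\ell=1-\ka,\qquad \delta=\Lambda(1)=\int\frac t{1+t}\,d\nu(t).
\end{align*}
Both numbers are positive and tend to $0$. In $D_+$ we have $-\pa_\theta\Psi_D=2\beta\ka\Im(z^2)\Lambda(z)$, by \eqref{Uu}. We divide \eqref{psitheta} by $\Im(z^2)$ and let $z\to1$ inside $D_+$, with $y>0$. Fatou's lemma gives
\begin{align}\label{fatou}
\delta\gtrsim\int_a^1\frac{\Im(\zeta^2)}{|1-\zeta^2|^2}\,\rho\,d\rho,\qquad \zeta=\rho e^{i\gamma(\rho)}.
\end{align}
For $\frac12\leq\rho\leq1$ and $0\leq\theta\leq\frac\pi4$ we have $|z^2+t|\asymp1+t$, so $\Lambda(z)\asymp\delta$. In this region
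\begin{align*}
u(\rho)-u(\rho e^{i\theta})\asymp\delta\theta^2,\qquad u(1-s)=2\ell s+O(s^2),
\end{align*}
where the second estimate uses the compactness of $\PP$. Let $s_0=c_0\min(\ell,\delta/\ell)$, with $c_0$ a small fixed constant. For $0<s\leq s_0$ it follows that
\begin{align*}
\gamma(1-s)<\frac\pi4,\qquad \gamma(1-s)\asymp\left(\frac{\ell s}\delta\right)^{1/2}\gtrsim s .
\end{align*}
The integrand of \eqref{fatou} at $\rho=1-s$ is then at least a constant times $1/\gamma(1-s)$. Therefore
\begin{align*}
\delta\gtrsim\int_0^{s_0}\left(\frac\delta{\ell s}\right)^{1/2}ds\asymp\min\left(\delta^{1/2},\frac\delta\ell\right).
\end{align*}
This is impossible when $\delta$ and $\ell$ both tend to $0$.
\end{proof}

\subsection{Step 5}

Restriction to a closed disk in $\HH$ identifies $\PP$ with a compact convex subset of a Banach space. So the fixed point index $\operatorname{ind}(T_\ka,\mathcal V)$ is defined for every relatively open $\mathcal V\subset\PP$ with no fixed point on its relative boundary. We use its standard properties \cite[Section 11]{Am}. It equals $1$ for a constant map with value in $\mathcal V$. It is unchanged when $\mathcal V$ is replaced by another admissible set containing the same fixed points, and it is $0$ if there are none. It is invariant under homotopies with no fixed points on the boundary, even if $\mathcal V$ varies as the slice of an open set in the product with the parameter interval.

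Let $\OO=\{p\in\PP:|p'(1)|<\frac12\}$. This set is open and convex, and it contains $1$. Its closure contains neither $z$ nor $1/z$.

\begin{lemma}\label{lemaindice}
For $\ka$ close to $1$ we have $T_\ka(\overline\OO)\subset\OO$ and $\operatorname{ind}(T_\ka,\OO)=1$.
\end{lemma}

\begin{proof}
Let $\ka_n=1-\ell_n\to1$, and let $p_n\in\overline\OO$ converge to $p$. Put $d=p'(1)\in[-\frac12,\frac12]$. By Taylor's formula,
\begin{align*}
\ell_n^{-2}u_n(1+\ell_nz)\to-2x-(1-d)x^2-(1+d)y^2
\end{align*}
locally uniformly. The limit is positive exactly on an ellipse $\tilde E$, with real center $z_0$ and ratio of semiaxes at most $\sqrt3$. The sets $\tilde D_n=\ell_n^{-1}(D_{n,+}-1)$ are connected, so they are uniformly bounded and converge to $\tilde E$ in $L^1$. The left half of $D_n$ contributes $O(\ell_n^2)$ to $g_{D_n}$ near $1$. By Lemma \ref{lemaintegrales}, uniformly for $z$ near $z_0$,
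\begin{align*}
\frac{f_{D_n}(1+\ell_nz)-1}{\ell_n}=\bar z-g_{\tilde D_n}(z)+O(\ell_n)\to z_0+Q(z-z_0),\qquad |Q|\leq2-\sqrt3 .
\end{align*}
Hence $f_{D_n}'(1+\ell_nz_0)\to Q$. Also $f_{D_n}(1)\to1$, so the second derivatives of $f_{D_n}$ are uniformly bounded near $1$. It follows that $(T_{\ka_n}p_n)'(1)\to Q$, and $|Q|<\frac12$. By compactness of $\overline\OO$, this proves the inclusion.

The maps $(1-s)T_\ka+s\cdot1$, with $0\leq s\leq1$, send $\overline\OO$ into $\OO$. So the index is that of the constant map $1$.
\end{proof}

\subsection{Step 6}

By Steps 3 and 4, the set $X=\NN\cup\{\mathbf e,\mathbf v\}$ is compact. Suppose that $\mathbf e$ and $\mathbf v$ lie in different components. Then $X$ is the disjoint union of two compact sets $X_{\mathbf e}\ni\mathbf e$ and $X_{\mathbf v}\ni\mathbf v$. Choose an open neighborhood $\mathcal V$ of $X_{\mathbf v}$ in $[0,1]\times\PP$ whose closure is disjoint from
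\begin{align*}
X_{\mathbf e}\ \cup\ \big([0,1]\times\{z,1/z\}\big)\ \cup\ \big(\{0\}\times\PP\big).
\end{align*}
There are no fixed points on $\pa\mathcal V$ with $0<\ka<1$. So the index of $T_\ka$ on the slice $\mathcal V_\ka$ does not depend on $\ka\in(0,1)$. For small $\ka$ the slice is empty, and the index is $0$.

For $\ka$ close to $1$, Lemma \ref{lemapuntos} shows that every $(\ka,p)\in\NN$ is close to $\mathbf v$. Such a point belongs to $X_{\mathbf v}$ and has $p\in\OO$. Hence $T_\ka$ has the same fixed points in $\mathcal V_\ka$ as in $\OO$, and the index is $1$ by Lemma \ref{lemaindice}. This contradiction shows that one component $X_0$ of $X$ contains both $\mathbf e$ and $\mathbf v$.

Send $(\ka,p)\in X_0\setminus\{\mathbf v\}$ to $(\Omega,\mu_D)$, and send $\mathbf v$ to $\left(0,\frac12(\delta_1+\delta_{-1})\right)$. The image of $\mathbf e$ is $(\Omega_*,\mu_{E_*})$. This map is continuous away from $\mathbf v$, by Step 1. As $(\ka,p)\to\mathbf v$ we have $\Omega\to0$ and $u\to-|z-1|^2$, so the connected set $D_+$ shrinks to the point $1$. Thus the map is also continuous at $\mathbf v$, and the nearby patches are of type (III). The map is injective, because $\ka p=f_D/(1-2\Omega)$. So it is a homeomorphism onto a compact connected set $\mathcal C$.

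Step 2 describes the patches that come from $\NN$. They are not ellipses, since $f_D$ is not linear. By Lemma \ref{lematipos} and the continuity of $U(0)$, the elements of type (I), including $\mathbf e$, form an open subset of $X_0$. The same is true of the elements of type (III) together with $\mathbf v$. Since $X_0$ is connected, the first set has a boundary point, and this point must be of type (II). The proof of Theorem \ref{teoconexion} is complete. \hfill$\Box$

\section{Invariance of the Herglotz class}\label{secinvariancia}

In this section we prove Theorem \ref{teoinvariancia}. From Section \ref{secconexion} we only use Lemma \ref{lemanivel}, whose proof does not depend on that theorem.

We start with a reduction. For $0<\ep<1$, the function $p_\ep(z)=p\left(\frac{z+\ep}{1+\ep z}\right)$ belongs to $\PP$, and its range is relatively compact in $\HH$. Moreover $p_\ep\to p$ as $\ep\to0$. By Lemma \ref{lemanivel}(d) and normality, it is enough to prove the theorem for $p_\ep$.

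So we assume that $q=\ka p=F'$ takes values in a closed disk $\mathcal K\subset\HH$ centered on the real axis. We apply the Schwarz--Pick lemma to $q-c$, for a small constant $c>0$. This gives $\vartheta<1$ such that
\begin{align}\label{pick}
|q'(z)|\Re z\leq\vartheta\Re q(z),\qquad z\in\HH .
\end{align}
The equation $q(x)=x$ has a solution $x_*\in(0,1)$. It is a critical point of $u$ on the real axis, where $u$ is concave in $x^2$. Hence it is a maximum there, and $u(x_*)>0$.

Given $\tau\geq0$ and $w\in\HH$, we look for $Z,W:[0,\tau]\to\HH$ such that
\begin{align}\label{sistema}
Z'=q(W)-Z,\qquad W'=W-q(Z),\qquad Z(0)=\overline{W(0)},\qquad W(\tau)=w .
\end{align}
This is a holomorphic Hamiltonian system. It conserves $F(Z)+F(W)-ZW$, and its flow preserves the form $dZ\wedge dW$.

\begin{lemma}\label{lemacontraccion}
Problem \eqref{sistema} has a unique solution, which depends smoothly on $(\tau,w)\in[0,\infty)\times\HH$. For fixed $w$ we have $W(0)\to x_*$ as $\tau\to\infty$.
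\end{lemma}

\begin{proof}
The problem is equivalent to
\begin{align}\label{integral}
\begin{aligned}
W(s)&=e^{s-\tau}w+\int_s^\tau e^{s-\sigma}q(Z(\sigma))\,d\sigma,\\
Z(s)&=e^{-s}\overline{W(0)}+\int_0^se^{\sigma-s}q(W(\sigma))\,d\sigma .
\end{aligned}
\end{align}
Both right-hand sides are convex combinations of points of $\HH$. Given a continuous $Z$, define $W$ by the first line and then a new $Z$ by the second. Call this map $\mathcal G$.

Give $\HH$ the hyperbolic metric $|dz|/\Re z$, and $C([0,\tau];\HH)$ the corresponding uniform distance, which is complete. For a probability measure $\lambda$, points $z_\sigma\in\HH$ and tangent vectors $\dot z_\sigma$, we have
\begin{align*}
\frac{\left|\int\dot z_\sigma\,d\lambda\right|}{\Re\int z_\sigma\,d\lambda}\leq\sup_\sigma\frac{|\dot z_\sigma|}{\Re z_\sigma}.
\end{align*}
Integrating along geodesics, we see that taking convex combinations does not increase the uniform distance. Conjugation is an isometry, and $q$ contracts by the factor $\vartheta$, by \eqref{pick}. So $\mathcal G$ is a contraction and has a unique fixed point.

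After rescaling $[0,\tau]$ to $[0,1]$, the map $\mathcal G$ is smooth in $(\tau,w,Z)$. At the fixed point, its derivative in $Z$ has norm at most $\vartheta$ for the norm $\sup|\dot Z|/\Re Z$. The implicit function theorem gives the smooth dependence.

For fixed $w$, the functions $Z$ and $W$ take values in the convex hull of $\mathcal K\cup\{w,\bar w\}$, and they are uniformly Lipschitz. Any limit of them as $\tau\to\infty$ solves \eqref{integral} with $\tau=\infty$ and without the term $e^{s-\tau}w$. By the same contraction estimate, this system has only one solution with relatively compact range in $\HH$. That solution is $Z=W=x_*$.
\end{proof}

For the solution of \eqref{sistema} we put $\Phi(\tau,w)=Z(\tau)$ and $W_0(\tau,w)=W(0)$. Note that $\Phi(0,w)=\bar w$. By the conservation law,
\begin{align}\label{energia}
\EE(\tau,w):=F(\Phi)+F(w)-w\Phi=u(W_0).
\end{align}
In particular $\EE$ is real. We also write $A=q(w)-\Phi$ and $B=w-q(\Phi)$ for the values of $Z'$ and $W'$ at time $\tau$.

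\begin{lemma}\label{lemamonotonia}
We have $\EE_\tau\geq0$. At every zero of $\EE$ we have $\EE_\tau>0$ and $B\neq0$.
\end{lemma}

\begin{proof}
Let $J$ be the real Jacobian of the map $w\mapsto W_0(\tau,w)$. The flow of the system provides a smooth left inverse of this map, so $J\neq0$. Since $J=1$ at $\tau=0$, it is always positive. The invariance of $dZ\wedge dW$ gives $d\Phi\wedge dw=d\overline{W_0}\wedge dW_0$ for fixed $\tau$. In other words,
\begin{align*}
\Phi_{\bar w}=J>0 .
\end{align*}
Differentiating the definition of $\EE$, we get
\begin{align*}
\EE_\tau=-B\Phi_\tau,\qquad \EE_w=A-B\Phi_w,\qquad \EE_{\bar w}=-BJ .
\end{align*}
Since $\EE$ is real, the last two quantities are conjugate. Hence
\begin{align}\label{AB}
A-B\Phi_w=-\overline BJ .
\end{align}
By uniqueness, $Z(s)=\Phi(s,W(s))$ along every solution. Differentiating in $s$ gives $A=\Phi_\tau+B\Phi_w+\overline BJ$. With \eqref{AB} we obtain $\Phi_\tau=-2\overline BJ$, and therefore
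\begin{align*}
\EE_\tau=2|B|^2J .
\end{align*}
If $B=0$, then $A=0$ by \eqref{AB}, so the solution is constant in time. In that case $W_0=w$ and $q(w)=\Phi=\bar w$. This says that $\nabla u(w)=0$, and Lemma \ref{lemanivel}(b) gives $\EE=u(w)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoinvariancia}]
Let $w\in\HH\setminus D_+$. By \eqref{energia} and Lemma \ref{lemacontraccion},
\begin{align*}
\EE(0,w)=u(w)\leq0,\qquad \lim_{\tau\to\infty}\EE(\tau,w)=u(x_*)>0 .
\end{align*}
By Lemma \ref{lemamonotonia}, $\EE(\cdot,w)$ has exactly one zero $\tau(w)$. The function $\tau(w)$ is continuous, vanishes on $\Gamma$, and is smooth where $u<0$. We define
\begin{align*}
S(w)=\Phi(\tau(w),w)\quad\text{for }w\in\HH\setminus D_+,\qquad S(w)=\bar w\quad\text{for }w\in D_+ .
\end{align*}
Then $S$ is a continuous map from $\HH$ to $\HH$. Where $u<0$ it satisfies $F(S)+F(w)-wS=0$. Applying $\pa_{\bar w}$ we find $BS_{\bar w}=0$, with $B\neq0$. So $S$ is holomorphic there.

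The function $f=S-g_D$ is continuous in $\HH$, holomorphic off $\Gamma$, and equal to $f_D$ in $D_+$. Since $\Gamma$ is locally an analytic arc, $f$ is holomorphic in $\HH$ by Morera's theorem. Moreover $\Re f\geq-\Re g_D$. The function $\Re g_D$ is continuous in the plane, tends to $0$ at infinity, and vanishes on the imaginary axis by symmetry. The minimum principle gives $\Re f\geq0$ in $\HH$.
\end{proof}

\appendix

\section{Basic integrals}

The first lemma is classical.

\begin{lemma}\label{lemaintegrales}
Let $E$ be the ellipse bounded by $z(\eta)=r_1\cos\eta+ir_2\sin\eta$, and let $Q=\frac{r_1-r_2}{r_1+r_2}$. Then $f_E(z)=Qz$ in $E$, and for $j\geq1$
\begin{align*}
\int_0^{2\pi}\log|z(\eta)-z(\eta')|\cos j\eta'\,d\eta'=-\pi\,\frac{1+Q^j}j\cos j\eta .
\end{align*}
\end{lemma}

\begin{proof}
Let $c=\frac12(r_1+r_2)$. The map $z=c(\xi+Q/\xi)$ sends $|\xi|>1$ conformally onto the exterior of $E$. On $\pa E$ we have $\bar z-Qz=c(1-Q^2)/\xi$. Consider the function given by the left-hand side in $E$ and by the right-hand side outside. It is continuous, it vanishes at infinity, and its $\bar z$-derivative is $1_E$. So it equals $g_E$. The integral follows from the expansion
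\begin{align*}
\log|z(\eta)-z(\eta')|&=\log c+\log|1-e^{i(\eta-\eta')}|+\log|1-Qe^{-i(\eta+\eta')}|\\
&=\log c-\sum_{j\geq1}\frac{\cos j(\eta-\eta')+Q^j\cos j(\eta+\eta')}{j}. \qedhere
\end{align*}
\end{proof}

For a bounded measurable set $G$ we define
\begin{align*}
M(G)=\Re\int_Gz^2\,dA,\qquad N(G)=\Re\int_G\bar z\,g_G(z)\,dA .
\end{align*}

\begin{lemma}\label{lemalobulos}
Let $G$ be a lobed set with opening $\gamma$. For $z$ in the open first quadrant,
\begin{align}\label{psitheta}
-\pa_\theta\Psi_G(z)=\frac1\pi\int_0^\infty\log\left(1+\frac{4\Im(z^2)\Im(\zeta^2)}{|z^2-\zeta^2|^2}\right)\rho\,d\rho\geq0,\qquad \zeta=\rho e^{i\gamma(\rho)}.
\end{align}
For $|z|<\rho$,
\begin{align}\label{arco}
2\Re\int_{-\gamma(\rho)}^{\gamma(\rho)}\frac{d\varphi}{\rho^2e^{2i\varphi}-z^2}\geq\frac{\sin2\gamma(\rho)}{\rho^2}\geq0 .
\end{align}
Finally,
\begin{align}\label{NM}
0\leq N(G)\leq\tfrac12M(G).
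\end{align}
The quantities $-\pa_\theta\Psi_G(z)$ and $N(G)$ are strictly positive unless $G$ is radial up to a null set.
\end{lemma}

\begin{proof}
Since $G=-G$,
\begin{align*}
\Psi_G(z)=-\frac2\pi\int_0^\infty\int_{-\gamma(\rho)}^{\gamma(\rho)}\log|z^2-\rho^2e^{2i\varphi}|\,d\varphi\,\rho\,d\rho .
\end{align*}
On the integrand, $\pa_\theta$ acts as $-\pa_\varphi$. Together with $|z^2-\bar\zeta^2|^2=|z^2-\zeta^2|^2+4\Im(z^2)\Im(\zeta^2)$, this gives \eqref{psitheta}.

For \eqref{arco}, put $\alpha=2\gamma(\rho)$ and $\lambda=z^2/\rho^2$. We substitute $\xi=e^{-2i\varphi}$ and deform the arc of integration to its chord. This gives
\begin{align*}
2\int_{-\gamma}^{\gamma}\frac{d\varphi}{e^{2i\varphi}-\lambda}=\int_{-\sin\alpha}^{\sin\alpha}\frac{ds}{1-\lambda(\cos\alpha-is)}.
\end{align*}
The last integrand has real part at least $\frac12$, because $|\lambda(\cos\alpha-is)|<1$.

For \eqref{NM}, we use $G=-G$ to write $g_G(z)=\frac1\pi\int_G\frac{z}{z^2-\zeta^2}\,dA(\zeta)$. Exchanging $z$ and $\zeta$ in the region $|z|>|\zeta|$, we obtain
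\begin{align*}
N(G)=\frac1\pi\iint_{\{z,\zeta\in G,\ |z|<|\zeta|\}}(|\zeta|^2-|z|^2)\Re\frac1{\zeta^2-z^2}\,dA(z)\,dA(\zeta).
\end{align*}
For fixed $z$ and $|\zeta|$, the angular integral in $\zeta$ is nonnegative by \eqref{arco}, and it is positive if $0<\gamma(|\zeta|)<\frac\pi2$. This gives the lower bound and its strict form. It also shows that the integral can only increase if $z$ is allowed to range over the whole disk $B_{|\zeta|}$. By the mean value property,
\begin{align*}
\frac1\pi\int_{B_{|\zeta|}}(|\zeta|^2-|z|^2)\Re\frac1{\zeta^2-z^2}\,dA(z)=\frac{|\zeta|^4}2\Re\frac1{\zeta^2}=\frac12\Re\zeta^2 .
\end{align*}
Integrating over $\zeta\in G$ gives the upper bound.
\end{proof}

\end{document}
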